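\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\P{\mathbf P}
\def\Q{\mathbf Q}
\def\eps{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\size}{size}

\title[Jump inequalities for singular multipliers]{Jump inequalities for multi-linear multipliers singular along a subspace}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the truncations of a multi-linear multiplier which is singular along a non-degenerate subspace of dimension $k<n/2$ satisfy the endpoint jump inequality of L\'epingle type, for all the exponents for which Muscalu, Tao and Thiele bounded the operator itself. For modulation invariant operators the truncations may be sharp, and the kernel need only be Dini continuous.
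\end{abstract}

\maketitle

\section{Introduction}

Fix $n\ge2$, and put $\Gamma=\{\xi\in\R^n:\xi_1+\dots+\xi_n=0\}$ and $e(x)=e^{2\pi ix}$. A bounded function $m$ on $\Gamma$ acts on tuples $f=(f_1,\dots,f_{n-1})$ of Schwartz functions on $\R$ by
$$T_mf(x)=\int m(\xi)\prod_{i<n}\hat f_i(\xi_i)e(x\xi_i)\,d\xi_1\dots d\xi_{n-1}.$$
Throughout, $\Gamma'\subset\Gamma$ is a subspace of dimension $k$, where $0\le k<n/2$. It is assumed non-degenerate: any $k$ of the $\xi_i$ form a system of coordinates on it. We write $\|\xi\|=\dist(\xi,\Gamma')$.

Muscalu, Tao and Thiele \cite[Theorem 1.1]{mtt} proved that if
\begin{equation}\label{symbol}
|\partial^\alpha m(\xi)|\le\|\xi\|^{-|\alpha|}
\end{equation}
for sufficiently many derivatives, then $T_m:L^{p_1}\times\dots\times L^{p_{n-1}}\to L^p$ whenever
\begin{equation}\label{holder}
1<p_1,\dots,p_{n-1}\le\infty,\qquad \frac1p=1-\frac1{p_n}=\sum_{i<n}\frac1{p_i}>0
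\end{equation}
and
\begin{equation}\label{range}
\sum_{i=1}^n\Big(\frac1{p_i}-\frac12\Big)_+<\frac n2-k.
\end{equation}
The case $k=0$ is the Coifman--Meyer theorem, and the case $n=3$, $k=1$ contains the Lacey--Thiele theorem \cite{lt} on the bilinear Hilbert transform.

For general $f_i\in L^{p_i}$ this defines $T_mf$ only as a limit in norm. Our aim is to show that the truncations of $T_m$ converge pointwise, and that they fluctuate no more than a martingale does. For a family $X=(X_t)$ with values in a Hilbert space, the $r$-variation is
$$V^rX=\sup_{t_0<t_1<\dots}\Big(\sum_j|X_{t_j}-X_{t_{j-1}}|^r\Big)^{1/r}.$$
The jump function $N_\lambda X$ is the supremum of those $N$ for which there are $t_1<t_1'\le\dots\le t_N<t_N'$ with $|X_{t_j'}-X_{t_j}|>\lambda$ for all $j$. Fix $\varphi\in C_c^\infty(\R)$ equal to $1$ near the origin, and for $t>0$ let $T^t$ be the operator with symbol $m(\xi)\varphi(t\|\xi\|)$.

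\begin{theorem}\label{main}
Suppose that $m$ satisfies \eqref{symbol} for $|\alpha|\le n$, that \eqref{holder} and \eqref{range} hold, and that $r>2$. Then for all Schwartz functions $f_i$ the family $X_t=T^tf$ satisfies
\begin{equation}\label{jump}
\sup_{\lambda>0}\big\|\lambda(N_\lambda X)^{1/2}\big\|_p+\|V^rX\|_p\le C\prod_{i<n}\|f_i\|_{p_i},
\end{equation}
where $C$ depends only on $\Gamma'$, $\varphi$, $r$ and the $p_i$.
\end{theorem}

The family $T^tf$ tends to $T_mf$ as $t\to0$ and to $0$ as $t\to\infty$. Hence $|T_mf|\le\sup_t|T^tf|\le V^rX$, and Theorem \ref{main} contains the theorem of \cite{mtt}, with an explicit number of derivatives. The map $f\mapsto(T^tf)_t$ extends to the closures of the Schwartz class in the $L^{p_i}$, with values in $L^p(\R;C[0,\infty])$. In particular $T^tf\to T_mf$ almost everywhere for all such $f$.

Symbols which are invariant under translations by $\Gamma'$ correspond to kernels on the space
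$$\Gamma^*=\{\gamma\in\R^n:\gamma\perp\Gamma',\ \gamma_n=0\},$$
which is dual to $\Gamma/\Gamma'$ and has dimension $d=n-k-1$. For these we can use sharp truncations, and no derivatives are needed. Assume that
\begin{equation}\label{dini}
|K(\gamma)|\le|\gamma|^{-d},\qquad|K(\gamma+h)-K(\gamma)|\le\varpi(|h|/|\gamma|)|\gamma|^{-d}\quad(2|h|\le|\gamma|),
\end{equation}
where $\varpi$ is non-decreasing and $\int_0^1\varpi(u)\,du/u\le1$. Put
$$\mathcal H_tf(x)=\int_{t<|\gamma|\le1}K(\gamma)\prod_{i<n}f_i(x+\gamma_i)\,d\gamma,\qquad
\mathcal A_tf(x)=\frac1{t^d}\int_{|\gamma|\le t}\prod_{i<n}f_i(x+\gamma_i)\,d\gamma.$$
For $t>1$ the first integral means $-\int_{1<|\gamma|\le t}$.

\begin{theorem}\label{kernel}
Suppose that $K$ satisfies \eqref{dini} and has integral zero on every annulus centered at the origin. If \eqref{holder} and \eqref{range} hold and $r>2$, then the families $\mathcal H_tf$ and $\mathcal A_tf$ satisfy \eqref{jump} for all $f_i\in L^{p_i}$.
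\end{theorem}

Thus the principal value integrals exist almost everywhere.

In the linear case such inequalities go back to L\'epingle and to Bourgain \cite{bourgain}; see \cite{jsw}. For $k\ge1$ the earlier work is mostly about modulation invariant operators with $n=3$. Lacey \cite{lacey} bounded the maximal truncations of the bilinear Hilbert transform, and Demeter \cite{demeter} proved convergence of its ergodic version. Variational bounds are due to Do, Oberlin and Palsson \cite{dop}, who need $r$ large for sharp averages; to Becker and Durcik \cite{bd}, who treat these averages for $1/r<\min(1/2,3/2-1/p)$; and to Zeng and Fan \cite{zf}, who treat the bilinear Hilbert transform for $r>2$. See also \cite{triangle} for the triangular Hilbert transform. For larger $n$ and $k$, Demeter, Tao and Thiele \cite{dtt} bounded the maximal averages, and Benea and Muscalu \cite{bm} proved sparse bounds for $T_m$ itself. We know of no earlier variational or jump estimate for $k\ge2$, or for general symbols \eqref{symbol} with $k=1$.

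The regularity in Theorem \ref{kernel} improves on earlier work even for the boundedness of the bilinear operator. Becker and Durcik \cite{bd} need an additional factor $|\log u|^4$ in the Dini integral when $p\ge1$. When $p<1$ their condition admits a H\"older modulus only if its exponent exceeds $1/p-1$. They ask whether boundedness can fail under the plain Dini condition. Theorem \ref{kernel} shows that it cannot, for any $p>2/3$.

We do not enlarge the set of admissible $k$ or $p_i$. For general symbols \eqref{range} is necessary up to its boundary, see Section \ref{remarks}. For particular kernels more is known: the bilinear Hilbert transform is bounded for $p>1/2$ \cite{ag,cyyz}, and the trilinear one is bounded on $L^3\times L^3\times L^3$ \cite{trilinear}. Our argument does not reach these cases.

The proof rests on two observations. The first is that the time-frequency estimates of \cite{mtt} survive, with uniform constants, for tiles of arbitrarily large area. This accounts for the Dini condition and the sharp truncations. The second is that no multi-frequency variational lemma is needed. On a union of trees with overlap $B$, sums over arbitrary subsets of tiles gain a small power of $B$. If the tiles are summed according to a clock which measures their accumulated energy, the partial sums are H\"older continuous of order $1/2$ in the mean, with a constant $B^C$. Chaining between these two bounds costs only $\log B$. The use of chaining together with the Rademacher--Menshov argument comes from \cite{bourgain}, its variational form from \cite{ll}, and the measurement of jumps by a $K$-functional from \cite{msz}.

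The paper is arranged as follows. Section \ref{discrete} reduces both theorems to a statement about tiles, and Section \ref{local} localizes it. Section \ref{trees} states three lemmas on trees, which are proved in Sections \ref{size-sec}--\ref{rank-sec}. Section \ref{chain-sec} contains the chaining argument, and Section \ref{conclusion} completes the proof.

\section{Preliminaries}

We write $X\lesssim Y$ for $X\le CY$. Constants may depend on $\Gamma'$, the exponents and the fixed cutoffs, but never on the area $D$ introduced below. Functions may take values in $\ell^2$. The uncentered maximal function is $M$, and $M_bf=(M|f|^b)^{1/b}$.

By \eqref{range} we can choose $2<q_i<\infty$, with dual exponents $a_i=q_i'$, such that
\begin{equation}\label{qs}
\sum_{i=1}^n\frac1{q_i}>k,\qquad a_i<p_i\quad(i<n),\qquad q_n>p.
\end{equation}
Choose $a_i<b_i<\min(2,p_i)$ for $i<n$, choose $\max(2,p)<q<q_n$, and put $b_n=q'$. Since $V^r$ decreases in $r$, we may assume that $r<q$ and $pr<2q$. Fix an integer $L\ge nq$.

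For an interval $I$ with center $c_I$ let
$$\rho_I(x)=1+\frac{(x-c_I)^2}{|I|^2},\qquad\langle f\rangle_{b,I}=\Big(\frac1{|I|}\int|f|^b\rho_I^{-L}\Big)^{1/b}\lesssim\inf_IM_bf.$$
Convolution with a modulated, $L^1$ normalized Schwartz function of width at most $|I|$ is bounded on $L^b(\rho_I^N)$ for every fixed real $N$. If $I\subset J$, then
\begin{equation}\label{far}
\langle f\chi_{\R\setminus3J}\rangle_{b,I}^b\lesssim\frac{|I|}{|J|}\langle f\rangle_{b,J}^b.
\end{equation}
With the weak type bound for $M$ this gives
\begin{equation}\label{weak}
\Big|\bigcup\{I\subset J\text{ dyadic}:\langle f\rangle_{b,I}>\lambda\langle f\rangle_{b,J}\}\Big|\lesssim\lambda^{-b}|J|.
\end{equation}

We use two standard facts, for which see \cite{ms}. The first is the John--Nirenberg inequality. For finitely many numbers $z_I\ge0$ indexed by dyadic intervals, the quantities
$$\sup_J|J|^{-1/u}\Big\|\sum_{I\subset J}z_I\chi_I\Big\|_u,\qquad0<u<\infty,$$
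are comparable. It suffices to take those $J$ for which $z_J\ne0$. A family of dyadic intervals, counted with multiplicity, is \emph{$B$-Carleson} if $\sum_{I\subset J}|I|\le B|J|$ for all dyadic $J$.

The second is the Littlewood--Paley inequality. If the $\psi_s$ have mean zero and lie in a bounded subset of the Schwartz class, then $f\mapsto(2^{-s}\psi_s(2^{-s}\cdot)*f)_{s\in\Z}$ maps $L^u$ to $L^u(\ell^2)$ for $1<u<\infty$. We also use its adjoint.

\begin{lemma}\label{average}
Let $1<u<v\le\infty$ and $\lambda\ge1$. Suppose that $w_j$ is supported in $\lambda I_j$ and $\|w_j\|_v\le z_j|I_j|^{1/v}$. If $E_j\subset I_j$ and $|E_j|\ge|I_j|/2$, then $\|\sum_j|w_j|\|_u\lesssim\lambda\|\sum_jz_j\chi_{E_j}\|_u$.
\end{lemma}

\begin{proof}
For $g\ge0$ we have $\int|w_j|g\le2\lambda z_j\int_{E_j}M_{v'}g$, and $M_{v'}$ is bounded on $L^{u'}$.
\end{proof}

Let $Y$ be continuous on $[0,1]$ or on $[1,2]$, and let $\Delta_\omega Y$ be its increment over an interval $\omega$. Let $Z^0+\dots+Z^j$ be the linear interpolant of $Y$ at the multiples of $2^{-j}$, so that $Y=\sum_{j\ge0}Z^j$. For $j\ge1$ the function $Z^j$ is a sum of disjoint tents. Hence, for $a\ge1$ and $j\ge0$,
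\begin{equation}\label{tents}
V^aZ^j\lesssim\Big(\sum_{\omega\text{ dyadic},\,|\omega|=2^{-j}}|\Delta_\omega Y|^a\Big)^{1/a}.
\end{equation}
Finally, for $X=(X_t)_{t>0}$ let $X^\flat=(X_{2^s})_{s\in\Z}$, and let $\mathcal VX$ be the $\ell^2$ norm in $s$ of the $2$-variations of $X$ on $[2^s,2^{s+1}]$. Cutting each increment at the first and the last power of two that it crosses gives, as in \cite{jsw},
\begin{equation}\label{longshort}
\lambda(N_\lambda X)^{1/2}\lesssim\lambda(N_{\lambda/3}X^\flat)^{1/2}+\mathcal VX,\qquad V^rX\lesssim V^rX^\flat+\mathcal VX.
\end{equation}

\section{Discretization}\label{discrete}

We assume a priori that the $f_i$, $i<n$, are non-zero Schwartz functions with compact spectrum. Put $R=2n$ and $C_0=100n^3$. After a dilation, $\varphi=1$ on $[0,4C_0]$ and $\varphi=0$ on $[C_1/2,\infty)$ for some $C_1$. Let
$$\Gamma_s=\{\eta\in\Gamma\cap2^{-s}\Z^n:C_0\le2^s\|\eta\|\le C_1\}.$$
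Choose smooth, real, even functions $\phi_i$ as follows. For $i<n$, $\phi_i$ is supported in $[-1,1]$ and its integer translates sum to $1$. The function $\phi_n$ equals $1$ on $[-n,n]$ and is supported in $[-R,R]$. Let $\pi^i_{s,\eta}$ have symbol $\phi_i(2^s(\xi-\eta_i))$.

\begin{definition}
Let $D\ge1$ be a power of two. A \emph{tile of area $D$} is a pair $P=(I,\eta)$, where $I$ is dyadic, $|I|=D2^s$ and $\eta\in\Gamma_s$. We write $I_P$, $\eta_P$, $s_P$ for these data, and put $\ell_P=2^{-s}$,
$$F_i(P)=\Big(\frac1{|I|}\int|\pi^i_{s,\eta}f_i|^{a_i}\rho_I^{-10L}\Big)^{1/a_i},\qquad\alpha_P=\prod_{i<n}F_i(P).$$
\end{definition}

\begin{definition}
A sequence $(G_s)_{s\in\Z}$ of $\ell^2$ valued functions is \emph{admissible} if, for some $D$ and some $s_0\in\Z$, we have $G_{s+s_0}=\sum_{\eta\in\Gamma_s}U_{s,\eta}$. Here the $U_{s,\eta}$ are bounded and continuous, all but finitely many vanish, $U_{s,\eta}$ has spectrum in $\{|\xi+\eta_n|\le(n-1)2^{-s}\}$, and
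\begin{equation}\label{coefficient}
\|\chi_IU_{s,\eta}\|_{q_n}\le\alpha_P|I|^{1/q_n}
\end{equation}
for every tile $P=(I,\eta)$ of area $D$ with $s_P=s$. A sequence has \emph{weight at most $w$} if it is a pointwise convergent sum $\sum_jw_jG^j$ of admissible sequences with $\sum|w_j|\le w$.
\end{definition}

\begin{theorem}\label{discretized}
Let $(G_s)$ have finitely many non-zero terms and weight at most $1$. Then $X_s=\sum_{s'\ge s}G_{s'}$ satisfies \eqref{jump}, and
$$\Big\|\Big(\sum_s|G_s|^2\Big)^{1/2}\Big\|_p\lesssim\prod_{i<n}\|f_i\|_{p_i}.$$
\end{theorem}

In the rest of this section we deduce the two main theorems from this one. By monotone convergence we may restrict $s$ to a finite range.

\begin{lemma}\label{smooth}
Let $m_s$ be $\ell^2$ valued symbols, supported in $2C_0\le2^s\|\xi\|\le C_1/2$, with $|\partial^\alpha m_s|\le2^{s|\alpha|}$ for $|\alpha|\le n$. Then $(T_{m_s}f)$ has weight $O(1)$.
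\end{lemma}

\begin{proof}
The support condition gives
\begin{equation}\label{expand}
T_{m_s}f=\sum_{\eta\in\Gamma_s}T_{m_s}(\pi^1_{s,\eta}f_1,\dots,\pi^{n-1}_{s,\eta}f_{n-1}).
\end{equation}
In each summand we may cut $m_s$ off smoothly to a cube of side $O(2^{-s})$. The summand then equals
$$\int_{\R^{n-1}}\kappa(y)\prod_{i<n}\pi^i_{s,\eta}f_i(x+y_i)\,dy,\qquad|\kappa(y)|\lesssim2^{-s(n-1)}(1+2^{-s}|y|)^{-n}.$$
For $j\ge0$ consider the part where $2^j\le1+2^{-s}|y|<2^{j+1}$. It has the required spectrum. If $P=(I,\eta)$ has area $2^j$ and $s_P=s$, then this part is $O(2^{-j}\alpha_P)$ on $I$. Now sum in $j$.
\end{proof}

For $\mathbf k:\Gamma^*\to\ell^2$ and an exponent $\beta$, put $[\mathbf k]=\sup_{|v|\le1}\|\mathbf k\cdot v\|_\beta$.

\begin{lemma}\label{rough}
There is $2\le\beta<\infty$ with the following property. Let $\mathbf k_s$ be supported in $|\gamma|\le2$ and have mean zero. Suppose that $[\mathbf k_s]\le w_0$, and that $[\mathbf k_s(\cdot+h)-\mathbf k_s]\le w_j$ whenever $j\ge0$ and $|h|\le2^{-j}$. Then the sequence
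$$G_s(x)=\int\mathbf k_s(\gamma)\prod_{i<n}f_i(x+2^s\gamma_i)\,d\gamma$$
has weight $O(\sum_jw_j)$.
\end{lemma}

\begin{proof}
The vector $(x+\gamma_i)_{i\le n}$ ranges over the orthogonal complement of $\Gamma'$. By non-degeneracy any $n-k$ of its entries are independent linear forms in $(x,\gamma)$. Therefore
$$\int_{|x|,|\gamma|\le1}\prod_{i\le n}|g_i(x+\gamma_i)|\,dx\,d\gamma\lesssim\prod_{i\le n}\|g_i\|_{L^{1/z_i}[-2,2]}$$
for $z\in\{0,1\}^n$ with $\sum z_i\le n-k$. By interpolation the same holds for all $z\in[0,1]^n$ with $\sum z_i\le n-k$. If $\beta$ is large, then \eqref{qs} allows the choice $z_i=\beta'/a_i$ for $i<n$ and $z_n=1-\beta'/q_n$. By duality,
\begin{equation}\label{mixed}
\Big\|\prod_{i<n}g_i(x+\gamma_i)\Big\|_{L^{q_n}(|x|\le1;\,L^{\beta'}(|\gamma|\le1))}\lesssim\prod_{i<n}\|g_i\|_{L^{a_i}[-2,2]}.
\end{equation}

The symbol of $G_s$ is $\check{\mathbf k}_s(2^s\xi)$, where $\check{\mathbf k}(\xi)=\int\mathbf k(\gamma)e(\gamma\cdot\xi)\,d\gamma$. Put $\Psi(\xi)=\varphi(\|\xi\|)-\varphi(2\|\xi\|)$, and split the symbol into the pieces $\check{\mathbf k}_s(2^s\xi)\Psi(2^{s-j}\xi)$, $j\in\Z$. For $j<0$, the mean zero condition and Lemma \ref{smooth}, at the scale $s-j$, give the weight $O(2^jw_0)$.

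Let $j\ge0$. Choose a basis $h_1,\dots,h_d$ of $\Gamma^*$ with $|h_a|\le1$, so short that $|h_a\cdot\xi|<1/2$ on the support of $\Psi$. The functions $1-e(h_a\cdot\xi)$ have no common zero there. So $\Psi=\sum_a(1-e(h_a\cdot\xi))\Psi_a$, where the $\Psi_a$ are smooth on $\Gamma/\Gamma'$ and vanish wherever $\Psi$ does. The kernel $\mathbf k'$ of the $j$th piece is thus a sum of the differences $\mathbf k_s-\mathbf k_s(\cdot-2^{-j}h_a)$, convolved with normalized Schwartz functions of width $2^{-j}$. Hence $[(1+|\gamma|)^N\mathbf k']\lesssim_Nw_j$ for every $N$.

Expand this piece as in \eqref{expand}, at the scale $s-j$. By H\"older's inequality the term indexed by $\eta$ is at most
$$C_Nw_j\Big\|(1+|\gamma|)^{-N}\prod_{i<n}\pi^i_{s-j,\eta}f_i(x+2^s\gamma_i)\Big\|_{L^{\beta'}_\gamma}.$$
Let $|I|=2^s$ and $P=(I,\eta)$, a tile of area $2^j$. Cover $\Gamma^*$ by unit balls. By a translated and rescaled form of \eqref{mixed}, the ball with center $\gamma_0$ contributes $O(w_j(1+|\gamma_0|)^{C-N}\alpha_P|I|^{1/q_n})$ to the $L^{q_n}(I)$ norm. For large $N$ this is summable, so the $j$th piece has weight $O(w_j)$.
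\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Lemma \ref{smooth} applies to $m(\xi)\Psi(2^s\xi)$, which is the symbol of $T^{2^s}-T^{2^{s+1}}$. So Theorem \ref{discretized} controls $X^\flat$. The variation of $X$ on $[2^s,2^{s+1}]$ is at most $\|\partial_uT^{2^su}f\|_{L^2_u[1,2]}$. Lemma \ref{smooth} also applies to the symbols $m(\xi)\partial_u\varphi(2^su\|\xi\|)$, with values in $L^2[1,2]\cong\ell^2$. So the square function estimate controls $\mathcal VX$. Now use \eqref{longshort}. The a priori assumption is removed by Fatou's lemma, since $N_\lambda$ and $V^r$ are lower semicontinuous under pointwise convergence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{kernel}]
Let $X$ be either family. Fix $l\ge0$, and let $G_s^l$ be the vector of increments of $X$ over $2^s\omega$, where $\omega\subset[1,2]$ runs over the dyadic intervals of length $2^{-l}$. It has the form in Lemma \ref{rough}, with a kernel of mean zero.

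For $\mathcal H_t$ the components of this kernel are $-2^{sd}K(2^s\gamma)\chi_\omega(|\gamma|)$. They have disjoint supports, and $\|v\|_{\ell^\beta}\le|v|$. By \eqref{dini} we may therefore take $w_0\lesssim2^{-l/\beta}$ and
$$w_j\lesssim2^{-l/\beta}\varpi(2^{-j})+2^{-\max(j,l)/\beta}\qquad(j\ge1).$$
For $\mathcal A_t$ the component indexed by $\omega=[t,t']$ is a bounded multiple of $\chi_\omega(|\gamma|)$, plus $O(2^{-l})$ times the characteristic function of $\{|\gamma|\le t\}$. The first part is treated as before. The second adds $O(2^{-l/2}2^{-j/\beta})$ to $w_j$, because $\|v\|_{\ell^1}\le2^{l/2}|v|$.

In both cases $G^l$ has weight $O((1+l)2^{-l/\beta})$. Theorem \ref{discretized} with $l=0$ controls $X^\flat$. By \eqref{tents} we have $\mathcal VX\lesssim\sum_l(\sum_s|G_s^l|^2)^{1/2}$, and the $L^p$ norms of these terms decay geometrically. So \eqref{jump} follows from \eqref{longshort}.

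A general $f_i\in L^{p_i}$ is the limit in $L^{a_i}_{\rm loc}$ of functions which satisfy the a priori assumption and have $L^{p_i}$ norm $O(\|f_i\|_{p_i})$. By \eqref{mixed}, the integrals defining $X_t$ converge absolutely for almost every $x$. Along a subsequence, the approximating families converge for almost every $x$, locally uniformly in $t>0$. Fatou's lemma finishes the proof.
\end{proof}

\section{Localization}\label{local}

The left side of \eqref{jump} is not subadditive. We therefore pass to a local quantity which is. For an interval $S$ put $\|h\|_S=(|S|^{-1}\int|h|^q\rho_S^L)^{1/q}$. For a family $X$ of functions define the seminorm
$$\mathcal J_S(X)=\sup_{\mu>0}\ \inf_{X=X'+X''+X'''}\big(\mu\|V^1X'\|_S+\|V^2X''\|_S+\mu^{2/r-1}\|V^rX'''\|_S\big).$$
The choice $\mu=1$ shows that $\|V^rX\|_S\le\mathcal J_S(X)$. For a tile $P=(I,\eta)$, define $\kappa_P$ by $\hat\kappa_P(\xi)=\phi_n((\xi+\eta_n)/\ell_P)$.

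\begin{theorem}\label{localized}
Let $S$ be dyadic, and let $\P$ be a finite set of tiles of area $D$ with $I_P\subset S$ and $\langle f_i\rangle_{b_i,I_P}\le1$ for all $i<n$. Let $u_P$ be supported on $I_P$, with $\|u_P\|_{q_n}\le\alpha_P|I_P|^{1/q_n}$. Put $h_P=\kappa_P*u_P$ and $X_s=\sum_{P\in\P:\,s_P\ge s}h_P$. Then $\mathcal J_S(X)\lesssim1$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{discretized}]
Take $u_P=\chi_IU_{s,\eta}$. By the condition on the spectrum, $U_{s,\eta}$ is the pointwise sum over $I$ of the $h_P$. By Fatou's lemma we may keep only finitely many admissible sequences, and finitely many tiles from each.

We use the stopping time of sparse domination, as in \cite{cdo,bm}. Start with the maximal intervals among all the $I_P$. Whenever $S$ has been chosen, also choose the maximal dyadic $I\subset S$ such that $\langle f_i\rangle_{b_i,I}>C\langle f_i\rangle_{b_i,S}$ for some $i<n$. If $C$ is large, then by \eqref{weak} the chosen intervals $S$ contain disjoint sets $E_S$ with $|E_S|\ge|S|/2$. Put
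$$\Theta_S=\prod_{i<n}\langle f_i\rangle_{b_i,S},\qquad\mathcal M=\prod_{i<n}M_{b_i}f_i.$$
Then $\Theta_S\lesssim\inf_S\mathcal M$ and $\|\mathcal M\|_p\lesssim\prod\|f_i\|_{p_i}$.

Assign each tile to the smallest chosen $S\supset I_P$. This splits $G=\sum_SG^S$ and $X=\sum_SX^S$. Theorem \ref{localized}, applied to each admissible sequence, and the triangle inequality give $\mathcal J_S(X^S)\lesssim\Theta_S$. In particular $\|\sum_sG_s^S\|_S\lesssim\Theta_S$. We may insert arbitrary signs in this sum, and averaging over them gives $\|(\sum_s|G^S_s|^2)^{1/2}\|_S\lesssim\Theta_S$.

We claim that for $z\in\{2,1,2/r\}$ and functions $H_S\ge0$,
\begin{equation}\label{sparse}
\|H_S\|_S\le\Theta_S^z\text{ for all }S\quad\Longrightarrow\quad\Big\|\sum_SH_S\Big\|_{p/z}\lesssim\|\mathcal M\|_p^z.
\end{equation}
Put $u=p/z$, so that $1/(2n)<u<q$. If $u\le1$, then H\"older's inequality and $L\ge nq$ give $\int H_S^u\lesssim\Theta_S^p|E_S|$, and we sum in $S$. If $u>1$, cut $H_S$ into its parts on $S$ and on $2^lS\setminus2^{l-1}S$, $l\ge1$. The $l$th part has $L^q$ norm $O(2^{-2nl}\Theta_S^z|S|^{1/q})$. Apply Lemma \ref{average} and sum in $l$. This proves \eqref{sparse}.

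The case $z=1$ gives the bounds for the square function and for $V^rX$. Given $\lambda$, decompose $X^S$ with $\mu=\lambda/\Theta_S$. The three variations then have $\|\cdot\|_S$ norms $O(\Theta_S^2/\lambda)$, $O(\Theta_S)$ and $O(\Theta_S^{2/r}\lambda^{1-2/r})$. Summing in $S$, we obtain $X=X'+X''+X'''$ with
$$\|\lambda V^1X'\|_{p/2}\lesssim\|\mathcal M\|_p^2,\qquad\|V^2X''\|_p\lesssim\|\mathcal M\|_p,\qquad\|\lambda^{2/r-1}V^rX'''\|_{pr/2}\lesssim\|\mathcal M\|_p^{2/r}.$$
Every $\lambda$-jump of $X$ is a $\lambda/3$-jump of one of the three parts. Hence
$$\lambda(N_\lambda X)^{1/2}\lesssim(\lambda V^1X')^{1/2}+V^2X''+(\lambda^{2/r-1}V^rX''')^{r/2},$$
and \eqref{jump} follows.
\end{proof}

The proof of Theorem \ref{localized} occupies Sections \ref{trees}--\ref{conclusion}. From now on $D$ is fixed.

\section{Trees}\label{trees}

We shall need trees of several shapes, and it is convenient to treat them together.

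\begin{definition}
Let $A\ge10R$. An \emph{$A$-system} is a finite set $\P$, each member of which carries a dyadic interval $I_P$, a frequency $\zeta_P\in\ell_P\Z$, where $\ell_P=D/|I_P|$, and a compact interval $W_P$ with
$$\{|\zeta-\zeta_P|\le10R\ell_P\}\subset W_P\subset\{|\zeta-\zeta_P|\le A\ell_P\}.$$
Each pair $(I_P,\zeta_P)$ may occur at most $A$ times. For dyadic $J$ and $\zeta\in\R$, the \emph{tree} with top $J$ and frequency $\zeta$ is
$$\P(J,\zeta)=\{P\in\P:I_P\subset J,\ \zeta\in W_P\}.$$
The \emph{size} of a function $F\ge0$ on $\P$ is the least $\sigma$ such that $F\le\sigma$ and, for all $J$ and $\zeta$,
$$\sum_{P\in\P(J,\zeta):\,|\zeta_P-\zeta|\ge5R\ell_P}|I_P|F(P)^2\le\sigma^2|J|.$$
\end{definition}

In the next two lemmas the constants may depend on $A$. A tree has $O(1)$ members with any given interval. Let $\phi$ be one of the $\phi_i$, let $\pi_P$ have symbol $\phi((\xi-\zeta_P)/\ell_P)$, and put
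$$\mathcal F_af(P)=\Big(\frac1{|I_P|}\int|\pi_Pf|^a\rho_{I_P}^{-10L}\Big)^{1/a}.$$

\begin{lemma}\label{size-lemma}
Let $1\le a<b\le2$. On an $A$-system, $\size(\mathcal F_af)\lesssim\sup_P\langle f\rangle_{b,I_P}$.
\end{lemma}

\begin{lemma}\label{selection}
Let $1<a<b\le2$ and $\delta>0$, and suppose that $\langle f\rangle_{b,I_P}\le1$ for all members of an $A$-system. Then there is a family of trees, outside whose union $\mathcal F_af$ has size at most $\delta$. Their tops are among the $I_P$ and are $O(\delta^{-a'})$-Carleson.
\end{lemma}

For $D=1$ these are variants of the size and selection lemmas of \cite{lt,mtt} and of the localized embedding theorem of \cite{do}.

Now let $\P$ be a finite set of tiles and $i\le n$. The distinct pairs $(I_P,\eta_{P,i})$ form a system in two natural ways: the \emph{narrow} one, with the smallest permitted $W_P$, and the \emph{wide} one, with the largest. Let $\sigma_i(\P)$ be the size of $F_i$ on the wide system. The function $f_n$, which enters through $F_n$, will be a dual function.

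\begin{lemma}\label{sum}
There are $A$ and $\eps>0$ such that the following holds. Let $\P$ be a finite set of tiles with intervals in a dyadic interval $J_0$, and suppose that $\langle f_i\rangle_{b_i,I_P}\le1$ for all $P\in\P$ and $i\le n$. Then
$$\sum_{P\in\P}|I_P|\prod_{i=1}^nF_i(P)\lesssim|J_0|\min_i\sigma_i(\P)^\eps.$$
\end{lemma}

\section{Proof of Lemma \ref{size-lemma}}\label{size-sec}

H\"older's inequality and the weighted bound for $\pi_P$ give
\begin{equation}\label{single}
\mathcal F_af(P)\lesssim\langle f\rangle_{b,I_P}.
\end{equation}
Fix $\zeta$. By the John--Nirenberg inequality with $u=b/2$, it suffices to prove
$$\Big\|\Big(\sum_{P\in\P(J,\zeta):\,|\zeta_P-\zeta|\ge5R\ell_P}\mathcal F_af(P)^2\chi_{I_P}\Big)^{1/2}\Big\|_b\lesssim|J|^{1/b}\langle f\rangle_{b,J}$$
when $J$ is one of the $I_P$. For $f\chi_{\R\setminus3J}$ this follows by summing \eqref{single} and \eqref{far} over the scales.

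For $g=f\chi_{3J}$ we use $\mathcal F_ag(P)\chi_{I_P}\lesssim M_a(\pi_Pg)$. At each scale the sum involves $O(1)$ different operators $\pi_P$, and their symbols are supported where $|\xi-\zeta|\sim\ell_P$. Apply the Fefferman--Stein inequality in $L^{b/a}(\ell^{2/a})$, and then the Littlewood--Paley inequality about the frequency $\zeta$. This gives the bound $O(\|g\|_b)$, as required.

\section{Proof of Lemma \ref{selection}}

We first prove the statement of the lemma for $a=b=2$. Write $F=\mathcal F_2f$.

\subsection*{Orthogonality}
Suppose that we have disjoint sets $T\subset\P$, each contained in a tree whose top $J_T$ is one of the $I_P$, with the following properties.
\begin{itemize}
\item[(i)] $F\le2\delta$ on $T$, and $\sum_{P\in T}|I_P|F(P)^2\ge\delta^2|J_T|$.
\item[(ii)] If $P\in T$, $P'\in T'$, $|I_{P'}|<|I_P|$ and $|\zeta_P-\zeta_{P'}|\le4R\ell_{P'}$, then $I_{P'}\cap J_T=\emptyset$.
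\end{itemize}
We claim that the $J_T$ are $O(\delta^{-2})$-Carleson. Passing to maximal tops, we may assume that all of them lie in one top $J$, so that $\langle f\rangle_{2,J}\le1$. By (i) it suffices to show that $\Sigma=\sum_T\sum_{P\in T}|I_P|F(P)^2$ is $O(|J|)$.

Put $g_P=\pi_P(\rho_{I_P}^{-10L}\pi_Pf)$ and $v_P=|g_P|\rho_{I_P}^{5L}$. Then $\|v_P\|_2\lesssim|I_P|^{1/2}F(P)$, and
$$\Sigma=\Big\langle f,\sum_Pg_P\Big\rangle\le|J|^{1/2}\Big(\sum_{P,P'}|\langle\rho_J^Lg_P,g_{P'}\rangle|\Big)^{1/2}.$$
So we must bound the double sum by $O(\Sigma)$. Write $I=I_P$ and $I'=I_{P'}$, and assume that $|I'|\le|I|$. Since $\rho_J^L$ is a polynomial, multiplication by it does not enlarge the spectrum. Thus only pairs with $|\zeta_P-\zeta_{P'}|\le2R\ell_{P'}$ contribute. Since $\rho_J\lesssim\rho_I$ and $\rho_I(c_{I'})\lesssim\rho_I\rho_{I'}$, we have
\begin{equation}\label{gram}
|\langle\rho_J^Lg_P,g_{P'}\rangle|\lesssim\rho_I(c_{I'})^{-4}\int v_Pv_{P'}\rho_{I'}^{-1}.
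\end{equation}
The pairs with $|I'|=|I|$ contribute $O(\Sigma)$, by Cauchy--Schwarz and Schur's test.

If $|I'|<|I|$, then Cauchy--Schwarz and (i) bound \eqref{gram} by a constant times
$$\delta|I'|\rho_I(c_{I'})^{-4}\inf_{I'}M_2v_P\lesssim\delta\int_{I'}\rho_I^{-4}M_2v_P.$$
Fix $P\in T$. By (ii) the intervals $I'$ which occur lie outside $J_T$. Applying (ii) to two of the $P'$ shows that those of different lengths are disjoint. Each occurs $O(1)$ times. We use Kolmogorov's inequality $\int_EM_2v\lesssim|E|^{1/2}\|v\|_2$ on the translates of $I$. It shows that the sum over $P'$ is at most a constant times
$$\delta\int_{\R\setminus J_T}\rho_I^{-4}M_2v_P\lesssim\delta^2|I|\Big(1+\frac{\dist(I,\R\setminus J_T)}{|I|}\Big)^{-2}.$$
Summing over $P\in T$ gives $O(\delta^2|J_T|)$. By (i) the sum over $T$ is $O(\Sigma)$, and the claim follows.

\subsection*{Selection}
We run several selections independently, and remove all the trees that they produce.

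For $j\ge0$ consider the members with $2^j\delta<F\le2^{j+1}\delta$. Select one with the longest interval, put $T=\{P\}$ and $J_T=I_P$, discard $\P(I_P,\zeta_P)$, and repeat. Properties (i) and (ii) hold, with $2^j\delta$ in place of $\delta$. So all the members with $F>\delta$ are covered by trees with $O(\delta^{-2})$-Carleson tops.

Split the members with $F\le\delta$ into $O(1)$ classes, in each of which distinct values of $\ell_P$ differ by a factor greater than $A$. Fix a class. For $\zeta\in\R$ and $J$ one of the $I_P$, let $T$ consist of the remaining members of the class which lie in $\P(J,\zeta)$ and have $\zeta_P\ge\zeta+5R\ell_P$. Among the pairs $(J,\zeta)$ for which $T$ satisfies (i), select one, say $(J_T,\zeta_T)$, with $\zeta$ maximal. This is possible because the eligible $\zeta$ form a compact set. Discard $\P(J_T,\zeta_T)$, and repeat for as long as possible. The $\zeta_T$ do not increase during this process.

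If $P$ and $P'$ are as in (ii), then $A\ell_P<\ell_{P'}$, and so
$$\zeta_{T'}\le\zeta_{P'}-5R\ell_{P'}\le\zeta_P-R\ell_{P'}<\zeta_P-A\ell_P\le\zeta_T.$$
Thus $T'$ was selected after $T$. Also $|\zeta_T-\zeta_{P'}|\le10R\ell_{P'}$, so that $\zeta_T\in W_{P'}$. Since $P'$ was not discarded, $I_{P'}\not\subset J_T$. As $|I_{P'}|<|J_T|$, this proves (ii).

We also run the mirror image of this selection, for $\zeta_P\le\zeta-5R\ell_P$. A tree with an arbitrary top splits into trees whose tops are maximal intervals $I_P$. Hence the members which survive all the selections have size $O(\delta)$. Replacing $\delta$ by a small multiple completes the case $a=b=2$.

\subsection*{Interpolation}
Now let $1<a<b\le2$, and define $\vartheta$ by $1/a=\vartheta+(1-\vartheta)/2$. Then $a'=2/(1-\vartheta)$. By H\"older's inequality, on any subset of $\P$,
$$\size(\mathcal F_ag)\le\size(\mathcal F_1g)^\vartheta\size(\mathcal F_2g)^{1-\vartheta}.$$
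Write $f=\sum_{l\ge0}f^l$, where $f^0$ is the part with $|f|\le1$ and $f^l$ is the part with $2^{l-1}<|f|\le2^l$. For $1<c\le2$ we have $\langle f^l\rangle_{c,I_P}\lesssim2^{l(1-b/c)}$. Since $b>a$, there are $c>1$ and $\eps>0$ such that
$$\vartheta(1-b/c)+(1-\vartheta)(1-b/2)=-2\eps.$$
Lemma \ref{size-lemma} gives $\size(\mathcal F_1f^l)\lesssim2^{l(1-b/c)}$. By the case already proved,
$$\size(\mathcal F_2f^l)\lesssim2^{l(1-b/2)}(2^{\eps l}\delta)^{a'/2}$$
outside a family of trees with $O((2^{\eps l}\delta)^{-a'})$-Carleson tops. Outside that family, $\size(\mathcal F_af^l)\lesssim2^{-\eps l}\delta$. Size is subadditive, so summing in $l$ proves the lemma.

\section{Proof of Lemma \ref{sum}}\label{rank-sec}

We follow the scheme of \cite{mtt}: fix $k-1$ of the frequencies, and then select trees in the remaining one-parameter family. The geometry enters through two facts about a tile $P=(I,\eta)$ and a point $\xi\in\Gamma'$.
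\begin{itemize}
\item[(R1)] If $|\eta_i-\xi_i|\le B\ell_P$ for $k$ indices $i$, then $|\eta-\xi|\lesssim(1+B)\ell_P$.
\item[(R2)] We have $|\eta_i-\xi_i|>10R\ell_P$ for at least two indices $i$.
\end{itemize}
The first follows from non-degeneracy, on comparing $\xi$ with the point of $\Gamma'$ nearest to $\eta$. For the second, note that $\eta-\xi$ has length at least $C_0\ell_P$ and that its entries sum to zero. Its second largest entry therefore has modulus at least $C_0n^{-3/2}\ell_P$.

The constant $A$ is specified below. By Lemma \ref{size-lemma} we may multiply the $f_i$ by a small constant so that all sizes on $A$-systems are at most $1$. Put $\sigma=\min_i\sigma_i(\P)$.

If $k=0$, then $|\eta_P|\le C_1\ell_P$ for all tiles, and we take $A\ge C_1$. Apply (R2) with $\xi=0$. Use Cauchy--Schwarz in the two indices that it provides, and the supremum in the others. This gives the bound $O(\sigma|J_0|)$.

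Let $k\ge1$. The $n$ indices play the same role here, so we may restrict to the tiles with $F_1^{q_1}\ge\dots\ge F_n^{q_n}>0$. Fix integers $0=\nu_0\le\nu_1\le\dots\le\nu_{k-1}$, and restrict further to
$$2^{-\nu_i-1}<F_i(P)^{q_i}\le2^{-\nu_i}\qquad(1\le i<k).$$
If $k>1$, apply Lemma \ref{selection} to the narrow system of index $1$, with $\delta^{q_1}=2^{-\nu_1-1}$. No member can survive. Inside each resulting tree do the same for the index $2$, and continue up to $k-1$. For every $k\ge1$ we obtain a cover of our tiles by sets $\Q$ with tops $J_\Q$, where
\begin{equation}\label{frozen}
\sum_\Q|J_\Q|\lesssim2^{\nu_1+\dots+\nu_{k-1}}|J_0|.
\end{equation}
For each $\Q$ there are numbers $\xi_1,\dots,\xi_{k-1}$ such that $|\eta_{P,i}-\xi_i|\le10R\ell_P$ for $P\in\Q$ and $i<k$.

Fix $\Q$, and let $\mathcal L\subset\Gamma'$ be the line with these first $k-1$ coordinates. For $i\ge k$ the $i$th coordinate is a bijection from $\mathcal L$ to $\R$. Put
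$$W_{P,i}=\{\xi_i:\xi\in\mathcal L,\ |\xi-\eta_P|\le A_0\ell_P\}.$$
By (R1) we can fix $A_0$, and then $A$, so that $\Q$ with the data $I_P$, $\eta_{P,i}$, $W_{P,i}$ is an $A$-system for each $i\ge k$. All these systems have the same trees, namely the sets
$$\{P\in\Q:I_P\subset J,\ |\eta_P-\xi|\le A_0\ell_P\},\qquad\xi\in\mathcal L.$$

Put $\Q_0=\Q$. Obtain $\Q_{\mu+1}$ from $\Q_\mu$ by removing, for each $i\ge k$, the trees given by Lemma \ref{selection} with $\delta^{q_i}=2^{-\mu-1}$. Then $F_i$ has size at most $2^{-\mu/q_i}$ on $\Q_\mu$, so $\Q_\mu$ is eventually empty. The set $\Q_\mu\setminus\Q_{\mu+1}$ is a union of trees whose tops have total length $O(2^\mu|J_\Q|)$.

Consider one such tree, with top $J$ and point $\xi$. For each of its tiles (R2) provides two indices $j,j'$, and they are necessarily at least $k$. Fix this pair, and put $\bar\mu=\max(\mu,\nu_{k-1})$. By the ordering of the $F_i^{q_i}$ we have $F_i\le2^{-\bar\mu/q_i}$ for all $i\ge k$. By Cauchy--Schwarz in $j$ and $j'$, the corresponding tiles contribute at most
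$$|J|\,2^{-\mu/q_j-\mu/q_{j'}}\prod_{i<k}2^{-\nu_i/q_i}\prod_{i\ge k,\ i\ne j,j'}2^{-\bar\mu/q_i}.$$
They also contribute $O(\sigma|J|)$, since each size or supremum of $F_i$ used here is $O(\sigma_i(\P))$.

Sum over the trees and over $\Q$, using \eqref{frozen}. In the first bound, $\mu$ and the $\nu_i$ then appear with the coefficients $1-1/q_j-1/q_{j'}$ and $1-1/q_i$. These are positive, so we may replace $\mu$ and the $\nu_i$ by $\bar\mu$. The whole sum is therefore at most a constant times
$$|J_0|\sum_{\bar\mu\ge0}(1+\bar\mu)^k\min\big(2^{\bar\mu(k-\sum_i1/q_i)},\,2^{k\bar\mu}\sigma\big).$$
By \eqref{qs} this is $O(\sigma^\eps|J_0|)$ for some $\eps>0$.

\section{Chaining}\label{chain-sec}

\begin{lemma}\label{chain}
Let $Y_t(x)$ be measurable in $x$ and continuous in $t\in[0,1]$. Suppose that for each $j\ge0$ and all choices of signs, with $\omega$ running over the dyadic subintervals of length $2^{-j}$,
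$$\Big\|\sum_\omega\pm\Delta_\omega Y\Big\|_S\le\delta,\qquad\|\Delta_\omega Y\|_S\le B|\omega|^{1/2}.$$
Then $\mathcal J_S(Y)\lesssim\delta\log(2+B/\delta)$.
\end{lemma}

\begin{proof}
Averaging over the signs gives $\|(\sum_\omega|\Delta_\omega Y|^2)^{1/2}\|_S\le\delta$. Put $\vartheta=1/2-1/r>0$. By \eqref{tents}, Cauchy--Schwarz, and Minkowski's inequality with $q\ge r$,
$$\|V^1Z^j\|_S\lesssim2^{j/2}\delta,\qquad\|V^2Z^j\|_S\lesssim\delta,\qquad\|V^rZ^j\|_S\lesssim2^{-j\vartheta}B.$$
Given $\mu$, let $Y'$ be the sum of the $Z^j$ with $2^j\le\mu^{-2}$. Let $Y'''$ be the sum of the remaining $Z^j$ with $2^{-j\vartheta}B\le\delta\mu^{2\vartheta}$. Summing geometric series, we find $\mu\|V^1Y'\|_S\lesssim\delta$ and $\mu^{2/r-1}\|V^rY'''\|_S\lesssim\delta$. The other $j$ satisfy $1<2^j\mu^2<(B/\delta)^{1/\vartheta}$. There are $O(\log(2+B/\delta))$ of them, and they form $Y''$.
\end{proof}

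\section{Conclusion of the proof}\label{conclusion}

We now prove Theorem \ref{localized}. Rescale so that $|S|=1$, and discard the tiles with $\alpha_P=0$.

\subsection*{Levels}
For $\nu\ge1$ and $1\le i\le k$, apply Lemma \ref{selection} with $\delta=2^{-\nu}$ to the wide system of index $i$. The \emph{level} of a tile is the least $\nu$ for which its $i$th pair lies in a selected tree for every $i\le k$. It is finite because $\alpha_P>0$. Let $\P_\nu$ be the set of tiles of level $\nu$. It suffices to show that $\P_\nu$ contributes $O(\nu2^{-\eps\nu})$ to $\mathcal J_S$, where $\eps\le1$ is as in Lemma \ref{sum}. Fix $\nu$. All sums below are over $\P_\nu$.

\subsection*{A bound with gain}
We claim that
\begin{equation}\label{gain}
\Big\|\sum_Pc_Ph_P\Big\|_S\lesssim2^{-\eps\nu}\qquad\text{whenever }|c_P|\le1.
\end{equation}
Since $q>2$, it suffices to pair the sum with a bounded function $f_n$ for which $\langle f_n\rangle_{q',S}=1$. By H\"older's inequality,
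$$\Big|\int h_P\cdot f_n\Big|=\Big|\int u_P\cdot\pi^n_{s_P,\eta_P}f_n\Big|\lesssim|I_P|\prod_{i=1}^nF_i(P).$$
If $\nu\ge2$, then $\P_\nu$ is a union of $k$ sets, on each of which some $\sigma_i$ is at most $2^{1-\nu}$. If $\nu=1$ we simply use $\sigma_1\lesssim1$. Sort the tiles by the least $l\ge0$ for which $\langle f_n\rangle_{q',I_P}\le2^l$. By \eqref{weak} the maximal intervals of the $l$th class have total length $O(2^{-lq'})$. Lemma \ref{sum}, applied on each of them, bounds the contribution of this class by $O(2^{-\eps\nu}2^{l-lq'})$. Summing in $l$ gives \eqref{gain}.

\subsection*{Energy}
Intersect $k$ selected trees, one for each index $i\le k$, and assign each tile to one intersection that contains it. (If $k=0$ there is a single set, with top $S$.) This partitions $\P_\nu$ into sets $T$. By (R1), each has a top $J_T\subset S$ and a point $\xi_T\in\Gamma'$ such that $I_P\subset J_T$ and $|\eta_P-\xi_T|\lesssim\ell_P$ for $P\in T$. The function $\mathcal N=\sum_T\chi_{J_T}$ is at most the product of the $k$ counting functions. So by the John--Nirenberg inequality, $\|\mathcal N\|_u\lesssim_u2^{C\nu}$ for all $1\le u<\infty$.

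Call $P\in T$ \emph{oscillating} if $|\eta_{P,n}-\xi_{T,n}|>10R\ell_P$. Put $\epsilon_P=\alpha_P^2$ if $P$ is oscillating, and $\epsilon_P=\alpha_P$ otherwise. In the first case at least one of the indices in (R2) is less than $n$. In the second case at least two are. Lemma \ref{size-lemma}, with a larger value of $A$, and Cauchy--Schwarz now give
$$\sum_{P\in T:\,I_P\subset J}\epsilon_P|I_P|\lesssim|J|\qquad\text{for all dyadic }J.$$
By John--Nirenberg, $E_T=\sum_{P\in T}\epsilon_P\chi_{I_P}$ satisfies $\|E_T\|_u^u\lesssim_u|J_T|$. The sum $E=\sum_TE_T$ is at most $\mathcal N(\sum_TE_T^{2u})^{1/(2u)}$. Hence
\begin{equation}\label{energy}
\|E\|_u\lesssim_u2^{C\nu}\qquad(1\le u<\infty).
\end{equation}

\subsection*{A bound with loss}
We cut the $h_P$ into pieces of compact support without losing their cancellation, as in \cite{mptt}. Let $1=\sum_{l\ge0}\theta_l$ be a smooth dyadic partition of unity on $\R$, where $\theta_0$ is supported in $|y|\le1$ and $\theta_l$ in $2^{l-2}\le|y|\le2^l$.

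If $P\in T$ is oscillating, then $e(\xi_{T,n}y)\kappa_P(y)$ has spectrum where $|\xi|\sim\ell_P$. It therefore equals $\ell_P\psi_P'(\ell_Py)$, where $\psi_P$ lies in a bounded subset of the Schwartz class and depends only on $T$, $s_P$ and $\eta_P$. Put
$$\kappa_{P,l}(y)=e(-\xi_{T,n}y)\,\ell_P\,(\psi_P\theta_l)'(\ell_Py).$$
For the other tiles put $\kappa_{P,l}(y)=\kappa_P(y)\theta_l(\ell_Py)$. Then $h_P=\sum_lh_{P,l}$, where $h_{P,l}=\kappa_{P,l}*u_P$ is supported in $2^{l+2}I_P$.

Fix $q<\tau<q_n$. We claim that for all coefficients $c_P$,
\begin{equation}\label{loss}
\Big\|\sum_Pc_Ph_{P,l}\Big\|_S\lesssim2^{C\nu-2l}\|Q_c\|_{2\tau},\qquad Q_c=\Big(\sum_P|c_P|^2\epsilon_P\chi_{I_P}\Big)^{1/2}.
\end{equation}
Put $H_T=\sum_{P\in T}c_Ph_{P,l}$. For every $N$ we have $\|H_T\|_\tau\lesssim_N2^{-Nl}\|Z_T\|_\tau$, where
$$Z_T=\Big(\sum_{P\in T\text{ osc.}}|c_P|^2\alpha_P^2\chi_{I_P}\Big)^{1/2}+\sum_{P\in T\text{ not osc.}}|c_P|\alpha_P\chi_{I_P}.$$
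For the non-oscillating tiles this is Lemma \ref{average}, since $\|\kappa_{P,l}\|_1$ decays faster than any power of $2^{-l}$. The oscillating tiles have $O(1)$ values of $\eta_P$ at each scale. The functions $2^{Nl}(\psi_P\theta_l)'$ have mean zero and are bounded in the Schwartz class. So the adjoint Littlewood--Paley inequality bounds the contribution of these tiles by $C_N2^{-Nl}\|\sum|c_Pu_P|^2\|_{\tau/2}^{1/2}$. Lemma \ref{average}, with the exponents $\tau/2$ and $q_n/2$, then gives the stated bound.

The function $H_T$ is supported in $2^{l+2}J_T$. Hence
$$\Big|\sum_TH_T\Big|\le\mathcal N_l\Big(\sum_T|H_T|^\tau\Big)^{1/\tau},\qquad\mathcal N_l=\sum_T\chi_{2^{l+2}J_T}.$$
By Lemma \ref{average}, $\|\mathcal N_l\|_u\lesssim2^{l+C\nu}$ for $1/u=1/q-1/\tau$. On the support of the sum, $\rho_S\lesssim4^l$. Since $\tau>2$, Cauchy--Schwarz gives $(\sum_TZ_T^\tau)^{1/\tau}\le(1+E^{1/2})Q_c$. Now \eqref{loss} follows from H\"older's inequality and \eqref{energy}, if $N$ is large.

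\subsection*{The clock}
Fix $l$, and let $g_P$ be functions supported in $2^{l+2}I_P$. This interval lies in an interval $\tilde I_P$ of length $2^{l+4}|I_P|$ from one of the three shifted dyadic grids
$$\{2^j([0,1)+z+(-1)^j\iota/3):j,z\in\Z\},\qquad\iota=0,1,2.$$
We treat the three groups of tiles separately, so we may assume that all the $\tilde I_P$ belong to one grid. Put $\tilde E=\sum_P\epsilon_P\chi_{\tilde I_P}$. Then $\|\tilde E\|_{2\tau}\lesssim2^{l+C\nu}$, by Lemma \ref{average} and \eqref{energy}. Define
$$z_P^-=\sum_{\tilde I_{P'}\supsetneq\tilde I_P}\epsilon_{P'},\qquad z_P^+=\sum_{\tilde I_{P'}\supseteq\tilde I_P}\epsilon_{P'},\qquad\Omega_P=\Big[\frac{z_P^-}{1+z_P^-},\frac{z_P^+}{1+z_P^+}\Big],$$
and
$$Y_t=\sum_P\frac{|\Omega_P\cap[0,t]|}{|\Omega_P|}\,g_P\qquad(0\le t\le1).$$

Fix $x$. The distinct intervals $\tilde I_P$ which contain $x$ form a chain. The corresponding $\Omega_P$ are adjacent, and they run from left to right as $s_P$ decreases. Hence
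$$\sum_{s_P\ge s}g_P(x)=Y_{z/(1+z)}(x),\qquad z=\sum_{s_P\ge s}\epsilon_P\chi_{\tilde I_P}(x).$$
This change of time is measurable in $x$ and monotone in $s$, so it increases none of the variations. Thus the partial sums of the $g_P$ have seminorm at most $\mathcal J_S(Y)$.

For an interval $\omega$ we have $\Delta_\omega Y=\sum_Pc_Pg_P$ with $c_P=|\Omega_P\cap\omega|/|\Omega_P|$. A signed sum of increments over disjoint intervals therefore has coefficients of modulus at most $1$. If $x\in\tilde I_P$, then $z_P^+-z_P^-\le(1+\tilde E(x))^2|\Omega_P|$. Using $c_P^2\le c_P$ and summing along the chain, we obtain $Q_c^2\le(1+\tilde E)^2|\omega|\chi_S$. Hence
\begin{equation}\label{holdercont}
\|Q_c\|_{2\tau}\lesssim2^{l+C\nu}|\omega|^{1/2}.
\end{equation}

First take $g_P=h_{P,l}$. By \eqref{loss}, \eqref{energy} and \eqref{holdercont}, Lemma \ref{chain} applies with $\delta=B=C2^{C_2\nu-l}$, for some integer $C_2$. So the terms with $l>l_0=(C_2+1)\nu$ contribute $O(2^{-\nu})$ in total.

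Finally take $l=l_0$ and $g_P=h_P-\sum_{l'>l_0}h_{P,l'}$, which is supported in $2^{l_0+2}I_P$. By \eqref{gain} and the bound just obtained for $l'>l_0$, the first hypothesis of Lemma \ref{chain} holds with $\delta=C2^{-\eps\nu}$. By \eqref{holdercont} and \eqref{loss}, summed over $l'\le l_0$, the second holds with $B=2^{C\nu}$. These terms therefore contribute $O(\nu2^{-\eps\nu})$. This proves Theorem \ref{localized}, and with it Theorems \ref{main} and \ref{kernel}.

\section{Remarks}\label{remarks}

The restriction $r>2$ cannot be removed. For $n=3$, $k=1$ and $f_2=1$, the $\mathcal A_t$ are the usual averages of $f_1$, whose $2$-variation is unbounded \cite{jw}.

For $k\ge1$, the range in Theorem \ref{main} is optimal up to its boundary. This is shown by the example of \cite{lacey,cdo}, which works in every rank. There are $\gtrsim N^k$ points $\eta\in\Gamma\cap\Z^n$ with $|\eta|\le N$ and $\|\eta\|\le C$. Let $m$ be a sum of bumps at these points, with signs. Let $f_i$ be a fixed function with small spectrum, multiplied by a Dirichlet kernel of degree $N$ if $p_i<2$, and by a Rudin--Shapiro polynomial with the same frequencies otherwise. Then $\|f_i\|_{p_i}\lesssim N^{1/2-(1/p_i-1/2)_+}$. Choose the signs so that they cancel those of the coefficients, apart from a random sign which depends only on $\eta_n$. Khintchine's inequality and Cauchy--Schwarz give $\|T_mf\|_p\gtrsim N^{k-1/2}$ for some choice. Boundedness thus forces $\sum_{i<n}(1/p_i-1/2)_+\le n/2-k$. The term $i=n$ in \eqref{range} is non-zero only when $p>2$, and then \eqref{range} always holds.

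For Schwartz functions $\mathcal A_tf\to0$ as $t\to\infty$. So Theorem \ref{kernel} and the limiting argument in its proof also bound $\sup_t|\mathcal A_tf|$ in $L^p$. It follows that the maximal truncations are bounded for every Calder\'on--Zygmund kernel satisfying \eqref{dini}, that is, when the integrals over annuli are merely bounded. Indeed, let $K_s$ be the part of $K$ on $2^s<|\gamma|\le2^{s+1}$, and write $\int K_s=B_{s+1}-B_s$ with $B_s$ bounded. Let $\Phi_s$ be the normalized characteristic function of the ball of radius $2^s$. After rescaling, Lemma \ref{rough} applies to $K_s-B_{s+1}\Phi_{s+1}+B_s\Phi_s$. The corrections telescope, and what is left of them, together with the incomplete annuli, is dominated by the maximal average of the $|f_i|$.

Finally, Theorem \ref{kernel} transfers to measure preserving flows $(\mathcal T^y)_{y\in\R}$, with $f_i(\mathcal T^{\gamma_i}x)$ in place of $f_i(x+\gamma_i)$. Following Calder\'on, restrict to $t\le N$ and apply the theorem to the functions $f_i(\mathcal T^yx)\chi_{[-2N,2N]}(y)$. Then integrate the $p$th power in $x$, use H\"older's inequality, and let $N\to\infty$. Thus the ergodic averages and the ergodic singular integrals of every rank $k<n/2$ converge almost everywhere, with the bound \eqref{jump} on their fluctuations.

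\begin{thebibliography}{99}
\bibitem{ag} N. J. Alves and L. Grafakos, \emph{The bilinear Hilbert transform in the full range of exponents}, arXiv:2612.22828.
\bibitem{bd} L. Becker and P. Durcik, \emph{The shifted bilinear Hilbert transform}, arXiv:2603.20173.
\bibitem{bm} C. Benea and C. Muscalu, \emph{Sparse domination via the helicoidal method}, arXiv:1707.05484.
\bibitem{bourgain} J. Bourgain, \emph{Pointwise ergodic theorems for arithmetic sets}, Publ. Math. IH\'ES 69 (1989).
\bibitem{cyyz} M. Cao, D. Yang, W. Yuan and Y. Zhao, \emph{The bilinear Hilbert transform in the full H\"older range}, arXiv:2612.20981.
\bibitem{cdo} A. Culiuc, F. Di Plinio and Y. Ou, \emph{Domination of multilinear singular integrals by positive sparse forms}, J. London Math. Soc. 98 (2018).
\bibitem{demeter} C. Demeter, \emph{Pointwise convergence of the ergodic bilinear Hilbert transform}, Illinois J. Math. 51 (2007).
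\bibitem{dtt} C. Demeter, T. Tao and C. Thiele, \emph{Maximal multilinear operators}, Trans. Amer. Math. Soc. 360 (2008).
\bibitem{do} F. Di Plinio and Y. Ou, \emph{A modulation invariant Carleson embedding theorem outside local $L^2$}, J. Anal. Math. 135 (2018).
\bibitem{dop} Y. Do, R. Oberlin and E. A. Palsson, \emph{Variation-norm and fluctuation estimates for ergodic bilinear averages}, Indiana Univ. Math. J. 66 (2017).
\bibitem{jsw} R. L. Jones, A. Seeger and J. Wright, \emph{Strong variational and jump inequalities in harmonic analysis}, Trans. Amer. Math. Soc. 360 (2008).
\bibitem{jw} R. L. Jones and G. Wang, \emph{Variation inequalities for the Fej\'er and Poisson kernels}, Trans. Amer. Math. Soc. 356 (2004).
\bibitem{lacey} M. Lacey, \emph{The bilinear maximal functions map into $L^p$ for $2/3<p\le1$}, Ann. of Math. 151 (2000).
\bibitem{lt} M. Lacey and C. Thiele, \emph{On Calder\'on's conjecture}, Ann. of Math. 149 (1999).
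\bibitem{ll} A. Lewko and M. Lewko, \emph{Estimates for the square variation of partial sums of Fourier series and their rearrangements}, J. Funct. Anal. 262 (2012).
\bibitem{msz} M. Mirek, E. M. Stein and P. Zorin-Kranich, \emph{Jump inequalities via real interpolation}, Math. Ann. 376 (2020).
\bibitem{mptt} C. Muscalu, J. Pipher, T. Tao and C. Thiele, \emph{Multi-parameter paraproducts}, Rev. Mat. Iberoam. 22 (2006).
\bibitem{ms} C. Muscalu and W. Schlag, \emph{Classical and multilinear harmonic analysis}, Vols. I and II, Cambridge University Press, 2013.
\bibitem{mtt} C. Muscalu, T. Tao and C. Thiele, \emph{Multi-linear operators given by singular multipliers}, J. Amer. Math. Soc. 15 (2002); arXiv:math/9910039.
\bibitem{triangle} OpenAI, \emph{Annular variation of the triangular Hilbert transform at the symmetric point}, preprint (2026), github.com/openai/math.
\bibitem{trilinear} OpenAI, \emph{An $L^3$ bound for the trilinear Hilbert transform}, preprint (2026), github.com/openai/math.
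\bibitem{zf} Y. Zeng and D. Fan, \emph{Variational estimates for the bilinear Hilbert transform}, arXiv:2611.20852.
\end{thebibliography}

\end{document}
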